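# The Baum–Connes conjecture with coefficients for mapping class groups and their finite extensions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All groups are countable. **BCC** denotes the Baum–Connes conjecture with coefficients. A group $H$ satisfies **BCCw** if $H\wr F$ satisfies BCC for every finite group $F$.

**Previous results.** Oyono-Oyono [Oy] proved BCC for pure braid groups. Schick [Sc] gave a criterion for passing BCC to torsion-free finite extensions, and deduced it for the full braid groups. Nishikawa and Petrosyan [NP], building on Lafforgue [La3], proved BCCw for hyperbolic groups and many relatively hyperbolic groups. They also showed that BCCw holds for a-T-menable groups and passes to subgroups, finite-index overgroups and extensions [NP, §4].

These permanence properties cover all finite extensions of braid groups. With the Birman and Birman–Hilden sequences, they also cover mapping class groups of genus at most two.

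In higher genus, injectivity of the assembly map [Ha, Ki], rapid decay [BM] and the Farrell–Jones conjecture [BB] are known. To my knowledge the Baum–Connes conjecture itself [BV, Question 4] has remained open in every genus at least three, even without coefficients.

**Theorem A.** *The mapping class group of every connected orientable surface of finite type satisfies BCCw.*

**Corollary B.** *Let $1\to H\to G\to Q\to1$ be exact. Suppose that a finite-index subgroup of $H$ embeds in a finite product of mapping class groups, and that $Q$ satisfies BCC. Then $G$ satisfies BCC.*

Indeed, every finite extension of $H$ satisfies BCC, so the extension theorem [CE, Oy] applies. Schick's result for pure braid groups is the case of a punctured disc with $G$ torsion-free. Here the genus is arbitrary, $G$ may have torsion, and $H$ needs no finiteness or cohomological property. I do not prove that BCC passes to finite extensions of arbitrary groups.

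**Method.** Every K-theory class of the reduced crossed product is first moved into the $\ell^1$-crossed product, where a transfer argument applies.

The first part deforms representations as Pytlik and Szwarc did [PS], on quasi-trees modelled on [BBF1, BBF2, BBFS]. Its Hilbert norms are inspired by [La3]. They rest on a new finiteness property of curves, analogous to Cannon's cone types.

The second part combines Lafforgue's weighted $\ell^1$ chain complexes [La1] with a theorem from the preprint of Durham, Minsky and Sisto [DMS], stated in §3.

## 2. Reduction to two propositions

Capping boundary components by punctured discs has abelian kernel, so assume that the surface $S$ has no boundary. Put $M=\operatorname{Mod}(S)$ and induct on the complexity $3g-3+p$. In complexity at most one, $M$ is virtually free. In higher complexity, cutting along a curve and induction show that every subgroup virtually fixing a curve satisfies BCCw.

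Call a $G$-C\*-algebra *stable* if it has the form $A_0\otimes\mathbb K$, with trivial action on $\mathbb K$. Direct sums of homomorphisms are formed using isometries in the multiplier algebra of $\mathbb K$.

**Proposition 1.** *There is a finite-index subgroup $\Gamma\le M$ such that, for $G=\Gamma^n\rtimes S_n$ with any $n$, and every stable $A$, the map $K_0(\ell^1(G,A))\to K_0(A\rtimes_rG)$ is onto.*

**Proposition 2.** *Let $G$ be as above, and suppose that $\Gamma^m\rtimes S_m$ satisfies BCC for $m<n$. There is a countable family $\mathcal F$ of subgroups satisfying BCC, including all finite subgroups, with the following property. If $N$ is stable and $H$-equivariantly contractible for all $H\in\mathcal F$, then $K_0(\ell^1(G,N))=0$.*

*Proof of Theorem A.* It suffices to prove BCC for these $G$, and we induct on $n$. By [MN, Me2], every separable $A$ lies in an exact triangle $P\to A\to N$ in $KK^G$. Here $P$ is in the localizing subcategory generated by algebras induced from $\mathcal F$, and $N\cong0$ in $KK^H$ for all $H\in\mathcal F$. Assembly is an isomorphism for $P$, and its domain vanishes for $N$.

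Put $\mathbb K_G=\mathbb K(\ell^2(G\times\mathbb N))$. Replace $N$ by the $KK^G$-equivalent algebra $\mathbb K_G\otimes q(\mathbb K_G\otimes N)$. By the Cuntz picture of equivariant KK-theory [Me1, §6], it is $H$-equivariantly contractible for every $H\in\mathcal F$. The two propositions, applied to $N$ and its suspension, give $K_*(N\rtimes_rG)=0$. ∎

## 3. Proof of Proposition 2

The group $M$ acts metrically properly and coboundedly on an injective metric space [HHP]. Hence so does $G$, on an $\ell^\infty$-product. Injective spaces have conical geodesic bicombings [Lg].

Cover this space by large open balls centred at the points $gx_0$. Nonempty intersections of balls are convex for the bicombing. So the nerve is a contractible, proper, cocompact $G$-complex with vertex set $G$. Let $X$ be its set of simplices. Put $\ell(g)=d(x_0,gx_0)$, and let $\ell(\sigma)$ be the maximum of $\ell$ on the vertices of $\sigma$.

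Let $C_h$ be the algebra of Higson functions on $X$, and write $C_h/c_0(X)=C(X_\infty)$. Let $\ell^1_s(G,-)$ denote the $\ell^1$-crossed product with weight $e^{s\ell}$. This functor is exact.

**Step 1: almost equivariant maps.** We use the following result [DMS, Theorem 8.1 and its proof].

> The group $M$ acts on a $\mathcal Z$-compactification of a Rips complex of $M$. This action is finitely amenable relative to the subgroups that are virtually cyclic or virtually fix a curve.

Thus, for some $d$ and every finite $F\subset\Gamma$ and $\epsilon>0$, the compactification maps continuously to a simplicial $\Gamma$-complex $L$ of dimension at most $d$ with such stabilizers. The map is $F$-equivariant up to $\epsilon$ in the $\ell^1$-metric, and its image lies in a finite subcomplex (see [Ba]).

In a $\mathcal Z$-compactification, translates of a compact set become small. Restricting to an orbit therefore gives a Higson map $f:\Gamma\to L$. For $y\in\Gamma^n=G/S_n$ with $y\neq1$, consider the point
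$$\sum_j\frac{|y_j|}{|y_1|+\dots+|y_n|}\,f(y_j)$$
of the join $L^{*n}$. This is again a Higson map, and it is almost $G$-equivariant at infinity. So it induces an almost equivariant map on $X_\infty$.

A simplex stabilizer in the join embeds in $H\times(\Gamma^m\rtimes S_m)$, where $m<n$ and $H$ satisfies BCCw. It therefore satisfies BCC.

After barycentric subdivision, we obtain asymptotically equivariant maps $f_m:X_\infty\to L_m$. The vertices of $L_m$ are coloured invariantly by $0,\dots,d'$, with $d'$ fixed and with distinct colours in each simplex. Let $\mathcal F$ consist of all vertex stabilizers and all finite subgroups.

**Step 2: $K_0(\ell^1_s(G,C_h\otimes N))=0$.** The ideal $c_0(X,N)$ is equivariantly contractible, so it suffices to treat $C(X_\infty,N)$. Put
$$D=\prod_mC(X_\infty,N)\Big/\bigoplus_mC(X_\infty,N).$$
Let $t_{m,j}(\xi)$ be the coefficient in $f_m(\xi)$ of its vertex $v_{m,j}(\xi)$ of colour $j$. The sequences $t_j=(t_{m,j})_m$ are invariant central multipliers of $D$ with sum one. Hence each open subset $U$ of the $d'$-simplex determines an invariant ideal $D_U$.

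Suppose $U\subset\{t_j>0\}$. Choose contractions $\alpha^v_r$ of $N$, equivariantly in the vertex $v$, with $\alpha_0^v=\mathrm{id}$ and $\alpha^v_1=0$. On representatives vanishing where $t_{m,j}=0$, define
$$\beta(a)_m(\xi)=\bigoplus_{l=1}^{k_m}\alpha^{v_{m,j}(\xi)}_{l/k_m}\big(a_m(\xi)\big).$$
This is an endomorphism of $D_U$. It is equivariant because, for fixed $g$ and $\delta>0$ and for large $m$, we have $v_{m,j}(g\xi)=gv_{m,j}(\xi)$ wherever $t_{m,j}(\xi)\ge\delta$.

Given a separable invariant subalgebra of $D_U$, let $k_m$ grow so fast that replacing $l$ by $l-1$ does not change $\beta$ on it. On that subalgebra, $\mathrm{id}\oplus\beta$ and $\beta\oplus0$ are then conjugate. Every K-theory class comes from such a subalgebra, so $K_*(\ell^1_s(G,D_U))=0$. Mayer–Vietoris gives $K_*(\ell^1_s(G,D))=0$.

Finally, put $K=K_0(\ell^1_s(G,C(X_\infty,N)))$. Lifting idempotents gives a map $K_0(\ell^1_s(G,D))\to\prod K/\bigoplus K$. The injective diagonal map from $K$ factors through it, so $K=0$.

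**Step 3: transfer.** Let $c_j(g)\in G$ be close to the point at distance $\min(j,\ell(g))$ along the combing line from $x_0$ to $gx_0$. Take $c_0(g)=1$, and $c_j(g)=g$ for $j>\ell(g)$. These maps are uniformly coarsely Lipschitz, and consecutive ones are uniformly close.

By cocompactness and acyclicity they extend to chain maps, with chain homotopies $h_j$ from $c_j$ to $c_{j+1}$. We can arrange that $h_j(\sigma)$ has bounded $\ell^1$-norm, is supported in $\{\ell\le j+C\}$, and vanishes for $j>\ell(\sigma)$. Thus $h=\sum h_j$ is bounded on $\ell^1(X,e^{s\ell})$ for every $s>0$, and it contracts the augmented complex.

Put $B=\ell^1(G,N)^+$. Let $\mathcal L$ be the Banach algebra of $X\times X$ matrices over $B$ with norm
$$\sup_\sigma\sum_{\sigma'}\|T_{\sigma'\sigma}\|\,e^{s(\ell(\sigma')-\ell(\sigma))}.$$
The matrices with finitely many nonzero rows are dense in a closed ideal $\mathcal J$, and $K_0(\mathcal J)=K_0(B)$.

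The formula $\psi(ag)_{g\sigma,\sigma}=\pm a(g\sigma)g$, with orientation signs, defines a unital homomorphism $\psi:\ell^1_s(G,C_h\otimes N)^+\to\mathcal L$. By the Higson condition, it commutes with the differential $\partial$ modulo $\mathcal J$.

For an idempotent matrix $e$, put $p=\psi(e)$. Modulo $\mathcal J$,
$$\big(p(\partial+h)p\big)^2=p+(php)^2,$$
and the last term is nilpotent. So $p(\partial+h)p$, from even to odd degrees, has an index in $K_0(B)$. This index is additive and homotopy invariant in $e$.

If $e$ has entries in $\ell^1_s(G,N)^+$, then $p$ commutes exactly with $\partial$ and the augmentation. Its index is then $[e]$. By Step 2, the map $K_0(\ell^1_s(G,N))\to K_0(\ell^1(G,N))$ is therefore zero. Every class in the target is represented by a finitely supported almost idempotent, so it lies in the image for small $s$. ∎

The rest of the paper proves Proposition 1.

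## 4. Walls

Fix a marking $\mu$, and identify $g\in M$ with $g\mu$. Subsurfaces are connected, essential, and not pairs of pants. Write $\pi_Z$ and $d_Z$ for projection to, and distance in, the curve graph of $Z$. We use these standard facts.

- Curve graphs are hyperbolic. The bounded geodesic image theorem (BGI) and the distance formula hold, and hierarchy paths project to uniform unparametrized quasigeodesics [MM]. Two curves with bounded projection distances have bounded intersection number.
- Behrstock's inequality holds [Be], and mapping class groups act acylindrically on non-annular curve graphs [Bo].
- Every triple in $M$ has a coarse median, which projects near the centres of the projected triangles. Let the *coarse interval* $I(g,h)$ consist of the elements whose projections all lie within a given constant of $[\pi_Zg,\pi_Zh]$. Its diameter is at most linear, and its cardinality at most polynomial, in $|g^{-1}h|$ [BM].

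Fix an integer $\theta$, depending only on $S$ and large compared with the constants in these facts.

A **wall** $W$ is one of the following.

- A curve $\gamma$. Its support is the annulus around $\gamma$, and we put $h_W=\pi_\gamma$.
- An ordered pair $(a,b)$ of curves at distance at least three in a non-annular subsurface $Y$. Its support is $Y$, its curves are $a$, $b$ and $\partial Y$, and
$$h_W(\alpha)=\tfrac12\big(d_Y(a,\alpha)+d_Y(a,b)-d_Y(b,\alpha)\big).$$

Let $d_W(u,v)$ be the diameter of $h_W(u)\cup h_W(v)$, ignoring curves that do not cut the support.

**Lemma 3.** *There are a finite-index subgroup $\Gamma$ and finitely many $\Gamma$-orbits of walls $\mathbf W_1,\dots,\mathbf W_k$ with these properties.*

(a) *For distinct $U,V,W$ in one orbit, $U$ cuts the support of $W$, $d_W(U,U)\le\theta/10$, and $\min\{d_W(U,V),d_V(U,W)\}\le\theta$.*

(b) *For some $K,C$ and all $g,h\in M$,*
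$$\sum_{\substack{Y\text{ non-annular}\\ d_Y(g,h)\ge K}}d_Y(g,h)\le C\cdot\#\Big\{W\in\bigcup\mathbf W_i: d_W(g,h)\ge100\theta\Big\}.$$

*Proof.* We follow the strategy of [BBF2]. Take all curves, and all pairs with intersection number below a large bound. They form finitely many $M$-orbits.

For (b), cut a hierarchy path from $g$ to $h$ into pieces that each progress about $200\theta$ in $Y$. If a piece has bounded projections to all proper subsurfaces of $Y$, its endpoints give one of our walls, with $d_W(g,h)\ge100\theta$. Otherwise it gives $Z\subsetneq Y$ with $d_Z(g,h)\ge K$, and BGI places $\partial Z$ near that piece. Each $W$ or $Z$ arises from boundedly many pieces for a given $Y$.

Each $Z$ also arises from boundedly many $Y$. If three such $Y$ overlapped pairwise, then in the middle one for Behrstock's order both $g$ and $h$ would project near $\partial Z$. Nested chains have bounded length, so Ramsey's theorem gives the bound. Now (b) follows by induction on the complexity of $Y$, since annular $Z$ are themselves walls.

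For (a), by [BBF1, §5] we can choose $\Gamma$ so that distinct translates of any subsurface overlap. For walls with different supports, (a) then follows from Behrstock's inequality.

For a wall $(a,b)$, acylindricity leaves only finitely many translates $(a',b')$ with the same support and $|h_W(a')-h_W(b')|>\theta/10$. Surface groups are conjugacy separable, so distinct curves are distinguished in a characteristic finite quotient of $\pi_1S$. Shrinking $\Gamma$ therefore excludes all these translates other than $(a,b)$. Do this for each $M$-orbit and take $\Gamma$ normal. The remaining inequality is the usual one for geodesics with bounded mutual projections in a hyperbolic space. ∎

From now on, constants may depend on these orbits.

**Lemma 4.** *If $x,x'$ are markings and $d_V(x,x')\ge\theta$, then $\pi_Z(V)$ is uniformly close to $[\pi_Zx,\pi_Zx']$ for every $Z$ cut by $V$.*

*Proof.* Let $Y$ be the support. The diameters of the sets $\pi_Z(V)$ are uniformly bounded. If $\partial Y$ cuts $Z$, use Behrstock's inequality or BGI. The case $Z=Y$ is clear.

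Otherwise $Z\subsetneq Y$ and $V=(a,b)$. The geodesic $[\pi_Yx,\pi_Yx']$ passes, in order, near two distant vertices $p,q$ of a fixed geodesic $[a,b]$. One of $[\pi_Yx,p]$ and $[q,\pi_Yx']$ stays away from $\partial Z$. So BGI bounds $d_Z(x,p)$ or $d_Z(q,x')$. Up to translation there are only finitely many tuples $(a,b,p,q)$, which finishes the proof. ∎

Until §8, fix one orbit $\mathbf W=\Gamma o$. Put $|y|=\min\{|g|:go=y\}$ and $B_r=\{y:|y|\le r\}$.

The *gate* of $g$ on $y$ is an element of $\Gamma$ that projects near $y$ in subsurfaces cut by $y$, and near $g$ in all others. It exists by the product structure of multicurve stabilizers. Let $\bar y$ be the gate of $1$. The walls $\bar y^{-1}y$ form a finite set, and $|\bar y|+1\asymp|y|+1$.

Call two walls, curves or group elements **$C$-opposite** if their Gromov product at $\pi_Z\mu$ is at most $C$ in every $Z$ that both cut. For $a\in\Gamma$, call $a\cdot y$ **$C$-reduced** if $a^{-1}$ and $y$ are $C$-opposite. Call it **strictly** $C$-reduced if also $d_Z(1,a^{-1})\le C$ whenever $y$ does not cut $Z$. Up to changing constants, $m\cdot(m^{-1}y)$ is strictly reduced exactly when $m\in I(1,\bar y)$.

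Put
$$H(y)=\{o,y\}\cup\{V:d_V(o,y)>2\theta\}.$$
We have the following facts, where $C'$ depends on $C$.

- **(H1)** If $V\in H(y)$, then $\bar V\in I(1,\bar y)$. So $H(y)$ is finite and $|V|=O(|y|+1)$.
- **(H2)** Anything $C$-opposite to $y$ is $C'$-opposite to all of $H(y)$.
- **(H3)** Only finitely many walls are $C$-opposite to themselves.
- **(H4)** If $b\cdot y$ and $a\cdot(by)$ are $C$-reduced, then $ab\cdot y$ is $C'$-reduced.

For (H1) and (H2), choose curves of $o$ and $y$ cutting the support of $V$, and apply Lemma 4 to the markings nearest $\mu$ that contain them. In (H3), all projections of the wall are near $\mu$. Statement (H4) is the triangle inequality in each curve graph.

## 5. Crossing patterns

Fix a finite-area hyperbolic metric on $S$. A *line* is a lift to $\mathbb H^2$ of a simple closed geodesic. For a finite set $P$ of lines and a curve $\beta$, put
$$\operatorname{pat}_P(\beta)=\big\{\{k\in P:k\text{ crosses }l\}: l\text{ a lift of }\beta\big\}.$$
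We use two facts.

- **(L1)** Let $\tilde\nu$ be a lift of a curve $\nu$. A line whose nearest-point projection to $\tilde\nu$ is longer than $\nu$ crosses or equals $\tilde\nu$. Otherwise it would cross its own translate.
- **(L2)** Suppose curves $\alpha_n$ have a Hausdorff limit containing a minimal lamination $\nu$. If $\nu$ is not closed and fills $Z$, then $\pi_Z\alpha_n$ converges to the boundary point $\nu$ [Kl]. If $\nu$ is closed and $\alpha_n\ne\nu$, then $d_\nu(\mu,\alpha_n)\to\infty$.

We pass to subsequences without comment.

**Lemma 5.** *Let $a,b$ be at distance at least three in the curve graph of $Y$, and define $h$ by the formula in §4. There is a finite $P$ such that $\operatorname{pat}_P(\alpha)=\operatorname{pat}_P(\beta)$ implies that either neither curve cuts $Y$, or both do and $|h(\alpha)-h(\beta)|\le\theta/10$. For non-annular $Y$, we can take $P$ in the closure of one component $\tilde Y$ of the preimage of $Y$.*

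*Proof.* Let $Y$ be non-annular, and let $P_n$ exhaust the lifts of $a$, $b$ and $\partial Y$ in that closure. Patterns eventually detect whether a curve cuts $Y$. Suppose that $\alpha_n,\beta_n$ are counterexamples for $P_n$, with Hausdorff limits $\lambda,\lambda'$.

Suppose first that $\lambda$ has a minimal component $\nu$ in the interior of $Y$. A leaf of $\nu$ in $\tilde Y$ is determined by the lifts of $a,b$ that it crosses. Equality of patterns therefore gives $\nu\subset\lambda'$. If $\nu$ fills $Y$, both sequences converge to the same boundary point. If it fills $Z\subsetneq Y$, possibly an annulus, then (L2) and BGI show that the geodesics from $\alpha_n,\beta_n$ to $a,b$ all pass near $\partial Z$. In both cases $h(\alpha_n)$ and $h(\beta_n)$ are close.

Otherwise, take a leaf of $\lambda$ crossing a lift of $a$ or $b$ in $\tilde Y$. Each of its ends crosses, or is asymptotic to, a boundary line. By (L1), a lift of $\alpha_n$ crosses both these lines for large $n$, and hence so does a lift of $\beta_n$. The two curves then share an essential arc in $Y$, again a contradiction.

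For an annulus, let $P_n$ exhaust all lines. Then $\lambda=\lambda'$. Eventually the curves both fail to cut the annulus, or have close projections, or twist unboundedly in the same direction. The direction is determined by the leaves of $\lambda$ spiralling onto the core. ∎

Call $P$ *connected* if its crossing graph is connected.

**Lemma 6.** *For every $C$ there is a finite colouring of the curves with the following property. Let $P$ be connected with $2\le|P|\le C$, and let $\beta$ be a curve. Assume:*

(i) *Every curve represented in $P$ is $C$-opposite to $\beta$.*

(ii) *Whenever $\nu$ is a curve with $d_\nu(\mu,\beta)>C$, the curves of $P$ crossing $\nu$ are within $d_\nu$-distance $C$ of each other, and deleting any one lift of $\nu$ leaves $P$ connected.*

*Then $\operatorname{pat}_P(\beta')=\operatorname{pat}_P(\beta)$ for every $\beta'$ of the same colour as $\beta$.*

*Proof.* Partition the curves into finitely many sets of small Hausdorff diameter. If no such partition works, there are counterexamples $P_n,\beta_n,\beta_n'$ in which both curves converge to one lamination $\lambda$. Neither curve is eventually a leaf of $\lambda$, since that would force $\beta_n=\beta_n'=\lambda$.

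Let $l_n$ be a lift of one curve whose pattern is not realized by the other. As $P_n$ contains crossing lines, some $k_n\in P_n$ is not a leaf of $\lambda$. After deck transformations, the projection of $k_n$ to $l_n$ meets a fixed compact set, and $l_n\to l$. Choose lifts $l_n'\to l$ of the other curve.

The patterns of $l_n$ and $l_n'$ differ. So some member of $P_n$ has an endpoint between corresponding endpoints $\zeta_n,\zeta_n'$ of these lines. These points converge to an endpoint $\zeta$ of $l$.

Crossing lines have intersecting projections to $l_n$. Follow a crossing chain of length at most $C$ from $k_n$ to the member just found. Some member of the chain must converge to a geodesic with endpoint $\zeta$. The limit of its underlying curves shares a minimal component with $\lambda$, contained in the limit set of the ray towards $\zeta$. By (i) and (L2), this component is a closed curve $\nu$. Thus $\zeta$ is an endpoint of a lift $\tilde\nu$.

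By (L1), $l_n$ and $l_n'$ cross $\tilde\nu$. They twist in the same direction, the one determined by $\lambda$. Hence $\zeta_n,\zeta_n'$ lie on one side of $\tilde\nu$, which we call the right.

Measure the *height* of a boundary point by its projection to $\tilde\nu$, with $\zeta$ at $-\infty$. For a line crossing $\tilde\nu$, its right height minus its left height measures its twisting. For $l_n$ and $l_n'$ this tends to $-\infty$. By (i) and (ii), for all members of $P_n$ crossing $\tilde\nu$ it equals $\delta_n+O(1)$, with $\delta_n$ bounded below. If there are no such members, put $\delta_n=0$. By (L1), the two endpoints of a member disjoint from $\tilde\nu$ have bounded height difference.

Follow crossing chains in $P_n\setminus\{\tilde\nu\}$. We find $a_n$ such that all left endpoints have height $a_n+O(1)$, and all right endpoints have height $a_n+\delta_n+O(1)$. Some endpoint of $k_n$ stays away from $\zeta$. So all right endpoints have heights bounded below. None can lie between $\zeta_n$ and $\zeta_n'$, a contradiction. ∎

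Call a function $f$ on $\mathbf W$ **regular** if for each $C$ there is a colouring $\kappa$, with polynomially many colours on $B_r$, such that
$$\kappa(y)=\kappa(y')\ \text{ and }\ a\cdot y,\ a\cdot y'\ C\text{-reduced}\quad\Longrightarrow\quad f(ay)=f(ay').$$
Finite tuples of regular functions are regular. Taking $a=1$ shows that a regular function has polynomially many values on $B_r$.

Put $\tau_P(y)=\{\operatorname{pat}_P(\beta):\beta\text{ a curve of }y\}$.

**Lemma 7.** (a) *Each $\tau_P$ is regular, with finite colourings.*

(b) *For each $C$ there are $P,C'$ with the following property. If $\tau_P(y)=\tau_P(y')$ and $a\cdot y$ is (strictly) $C$-reduced, then $a\cdot y'$ is (strictly) $C'$-reduced.*

*Proof.* (a) Enlarge $P$ to a connected set. For each member, add a nearby line crossing it and all its neighbours; a high Dehn twist provides one. The enlarged set stays connected after deleting any one member. Apply Lemma 6 to its image under a lift of $a^{-1}$, whose curves all project near $a^{-1}$.

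(b) Choose $L$ so that every $z$ with $L\le|z|\le2L$ has a projection distance $d_Z(1,z)$ much larger than $C$. Let $P$ contain the sets supplied by Lemma 5 for these finitely many segments.

Let $u$ be the median of $1$, $a^{-1}$ and $\bar y'$. In the strict case, use the gate of $a^{-1}$ on $y'$ in place of $\bar y'$. If the conclusion fails for large $C'$, then $|u|$ is large. So a hierarchy path from $1$ to $u$ contains such a $z$.

In the corresponding $Z$, the point $z$ lies near the geodesic from $1$ to $a^{-1}$. If $y'$ cuts $Z$, it also lies near the geodesic from $1$ to $y'$, and hence near that to $y$. Otherwise we are in the strict case and $y$ does not cut $Z$ either. Both alternatives contradict the hypothesis on $a\cdot y$. ∎

Write $\tau_C$ for the function in (b). Let $D_C(y)$ be the set of $a$ such that $a\cdot y'$ is $C$-reduced for some $y'$ with $\tau_C(y')=\tau_C(y)$. Define $D^s_C(y)$ likewise using strict reducedness. These sets depend only on $\tau_C(y)$, and they describe reducedness up to a change of constant.

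Next we replace $d_W$ by a symmetric, $\Gamma$-invariant function $\hat d_W$ with $|\hat d_W-d_W|\le\theta$.

For curves, let $\hat d_\gamma(\alpha,\beta)$ be the largest intersection number of an arc of $\alpha$ with an arc of $\beta$, both crossing the annular cover of $\gamma$.

For pairs, Lemma 5 gives a function $h'$ of $\tau_P$ within $\theta/4$ of $h_o$. Put
$$\hat h_o(V)=\min_{g\in\operatorname{Stab}(o)}h'(gV).$$
The elements acting trivially on the support have finite index in this stabilizer, and they preserve $\tau_P$. So $\hat h_o$ is a function of some $\tau_{P'}$. Set $\hat h_{go}(V)=\hat h_o(g^{-1}V)$ and $\hat d_W(U,V)=|\hat h_W(U)-\hat h_W(V)|$.

The **basic relations** are equality and the ternary relations $\hat d_W(U,V)\ge K$, for $K\in\{6\theta,10\theta,20\theta,30\theta\}$. The latter are declared false when $W\in\{U,V\}$.

**Lemma 8.** *For each $C$ there is a finite colouring of $\mathbf W$ with the following property. Suppose that $V,V'$ have the same colour and are both $C$-opposite to $U$ and $U'$. Then replacing $V$ by $V'$ changes no basic relation among $U,U',V$.*

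*Proof.* If $V\in H(U)\cup H(U')$, then $V$ lies in a fixed finite set, by (H2) and (H3). Give each wall in this set its own colour. This handles equality and the relations $\hat d_V(U,U')\ge K$. It remains to treat $\hat d_{U'}(U,V)\ge K$.

For pairs, write $U'=go$ with $g$ near $\bar U'$. Then $g^{-1}\cdot V$ and $g^{-1}\cdot V'$ are uniformly reduced, and Lemma 7(a) applies.

For curves, write $(U,U',V)=(\alpha,\gamma,\beta)$ and take $C_1\gg C+\theta$. If $d_\gamma(\mu,\beta)>C_1$, then $\gamma$ lies in a fixed finite set, again by (H2) and (H3). Record these inequalities in the colour of $\beta$. When one holds, opposition makes the relation true for both $V$ and $V'$.

Otherwise, suppose $\hat d_\gamma(\alpha,\beta)\ge K$. This says that some lift of $\beta$ crosses every member of a set
$$P=\{\tilde\gamma,\ \gamma\tilde\alpha,\dots,\gamma^K\tilde\alpha\},$$
where $\tilde\alpha$ crosses $\tilde\gamma$. We check hypothesis (ii) of Lemma 6. If $d_\nu(\mu,\beta)>C_1$, then $\nu\ne\gamma$, so deleting a lift of $\nu$ leaves $P$ connected. If $\alpha$ and $\gamma$ both cross $\nu$, opposition gives $d_\nu(\gamma,\beta)>\theta$. Behrstock's inequality then gives, in turn,
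$$d_\gamma(\nu,\beta)\le\theta,\qquad d_\gamma(\alpha,\nu)>\theta,\qquad d_\nu(\alpha,\gamma)\le\theta.$$
So Lemma 6 transfers the relation to $V'$. Exchange $V$ and $V'$ for the converse. ∎

## 6. Standard paths

Put $\mathbf W_K(x,y)=\{W\ne x,y:d_W(x,y)\ge K\}$. Lemma 3(a) has the following usual consequences (compare [BBF1, §3]).

- The finite set $\mathbf W_{4\theta}(x,y)$ is totally ordered by $U<V\iff d_U(x,V)>\theta$. If $U<V$, then $d_V(x,U)\le\theta$ and $d_U(V,y)\le\theta$. Adjoin $x$ and $y$ as first and last elements.
- If $U<V$ and $d_W(U,V)\ge6\theta$, then $U<W<V$. Whenever $U<W<V$, we have $|d_W(U,V)-d_W(x,y)|\le2\theta$.
- If $d_{W_i}(W_{i-1},W_{i+1})\ge9\theta$ along a sequence, then its terms are distinct and $d_{W_i}(W_j,W_l)\ge7\theta$ for $j<i<l$.

The next definition is a variant of the forcing sequences of [BBFS]. For $x\neq y$, a *chain* is a sequence $x=W_0,\dots,W_m=y$ such that
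$$\hat d_{W_i}(W_{i-1},W_{i+1})\ge10\theta\quad(0<i<m),$$
and no wall $W$ satisfies $\hat d_W(W_i,W_{i+1})\ge20\theta$ for any $i$.

Listing $\mathbf W_{13\theta}(x,y)$ gives a chain. Every chain passes through every $W\in\mathbf W_{23\theta}(x,y)$. For such $W$, the chains from $x$ to $y$ are exactly the concatenations of chains from $x$ to $W$ and from $W$ to $y$.

Let $\mathbf K(x,y)$ consist of the walls occurring as $W_i$ in some chain with $\hat d_{W_i}(W_{i-1},W_{i+1})\ge30\theta$. Put $\mathbf K(x,x)=\emptyset$. Then
$$\mathbf W_{33\theta}(x,y)\subset\mathbf K(x,y)\subset\mathbf W_{27\theta}(x,y).$$
For $W\in\mathbf W_{23\theta}(x,y)$, the parts of $\mathbf K(x,y)$ before and after $W$ are exactly $\mathbf K(x,W)$ and $\mathbf K(W,y)$.

Write $[x,y]=\{x\}\cup\mathbf K(x,y)\cup\{y\}$. Let $\operatorname{par}_x(y)$ be the predecessor of $y$ in this path, with $\operatorname{par}_x(x)=x$. Put $\operatorname{par}=\operatorname{par}_o$. Its iterates run down $[o,y]$.

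**Lemma 9.** *Apart from at most three elements, $\mathbf K(x,z)$ consists of an initial segment shared with $\mathbf K(x,y)$ and a final segment shared with $\mathbf K(y,z)$.*

*Proof.* List it as $W_1<\dots<W_m$. Let $j$ be the first index with $W_j=y$ or $d_{W_j}(y,z)>2\theta$, or $m+1$ if there is none. When these walls exist, $W_{j-1}\in\mathbf W_{25\theta}(x,y)$, and Lemma 3(a) gives $W_{j+1}\in\mathbf W_{25\theta}(y,z)$. Split the paths at these walls. ∎

Consequently $t(x,y)=|\mathbf K(x,y)|+3$, for $x\ne y$, defines a $\Gamma$-invariant metric. Fibres of $\operatorname{par}^c$ have $t$-diameter at most $2c+6$. Conversely, by Lemma 9, a set of diameter at most $D<c$ meets at most $2D+1$ such fibres.

**Lemma 10.** *For each $C$ there is a finite colouring $\chi$ with the following property. For $C$-opposite $x,y$, the pair $(\chi(x),y)$ determines which of two cases holds:*

1. *$\operatorname{par}_x(y)$ lies in $H(y)$ and is determined by $(\chi(x),y)$;*
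2. *$\operatorname{par}_x(y)$ is determined by $(x,\chi(y))$.*

*Proof.* By (H2), all of $H(x)$ is $C_1$-opposite to all of $H(y)$. Take the colouring of Lemma 8 for $C_1$.

Make $H(x)$ a finite relational structure, recording the element $x$, the colours and the basic relations. Also record, for each pair $U,U'$ and each colour, the basic relations with a third wall of that colour that is $C_1$-opposite to both. This is well defined by Lemma 8, and the signature is finite.

All basic relations on $H(x)\cup H(y)$ are now definable without quantifiers in the disjoint union of the two structures. Common elements are recognized by their individual colours.

The statement $W\in\mathbf K(x,y)$ is expressed there by a fixed monadic second-order formula. Indeed, a chain is specified by its set of members, ordered by $\hat d_U(x,V)\ge6\theta$. These members lie in $H(x)\cup H(y)$. So does any wall violating the second chain condition for a sequence satisfying the first.

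We use the Feferman–Vaught composition theorem (see [Li, Chapter 7]). It says that there are finitely many monadic second-order theories of a given quantifier rank, and that the theories of two structures determine that of their disjoint union.

Let $\chi(x)$ be the theory of $H(x)$ of sufficiently large fixed rank. Then $(\chi(x),y)$ determines $\mathbf K(x,y)\cap H(y)$, and $(x,\chi(y))$ determines $\mathbf K(x,y)\cap H(x)$.

By Lemma 3(a), the first set is a final segment, and its order is determined by $y$. If it is nonempty, we are in case 1. Otherwise $\mathbf K(x,y)$ equals the second set, whose order is determined by $x$, and we are in case 2. ∎

**Lemma 11.** *If $f$ is regular, then for each $C$ so is*
$$f^\sharp(y)=\Big(\tau_C(y),\ \big(f(ay),\,f(\operatorname{par}_{a^{-1}o}y)\big)_{a\in D_C(y)}\Big).$$

*Proof.* Let $b\cdot y$ be $C_1$-reduced. Then $b$ and a finite colour of $y$ determine $\tau_C(by)$, and hence $D_C(by)$. For $a$ in this set, $ab\cdot y$ is uniformly reduced by (H4). So $f(aby)$ is determined by $a$, $b$ and a colour of $y$.

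The remaining entry is $f(b\operatorname{par}_xy)$, where $x=(ab)^{-1}o$ is uniformly opposite to $y$. In case 2 of Lemma 10 it is determined by $a,b,\chi(y)$. In case 1, the product $b\cdot\operatorname{par}_xy$ is uniformly reduced by (H2), so it suffices to know the regularity colour of $\operatorname{par}_xy$.

For each of the finitely many values of $\chi(x)$, record the case and, in case 1, that colour. By (H1), this uses polynomially many colours on $B_r$. ∎

## 7. Hilbert norms and representations

A *system* is an indexed family of subsets of $\mathbf W$ in which each $y$ belongs to at most polynomially many members, in terms of $|y|$. It defines a Hilbert seminorm on the finitely supported functions $\mathbb C[\mathbf W]$:
$$N_{\mathcal S}(\phi)^2=\sum_{Z\in\mathcal S}\Big|\sum_{y\in Z}\phi(y)\Big|^2.$$

Write $\mathcal T\preceq\mathcal S$ if, on $B_r$, each member of $\mathcal T$ is a disjoint union of polynomially many members of $\mathcal S$. Cauchy–Schwarz then gives $N_{\mathcal T}\le\operatorname{poly}(r)N_{\mathcal S}$ on $\mathbb C[B_r]$. The *meet* of two systems consists of their pairwise intersections. Meets respect $\preceq$.

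For regular $f$ and large $C$, let $\mathcal S(f,C)$ consist of the sets
$$Z_{m,v}=\{y: m\in D_C^s(m^{-1}y),\ f(m^{-1}y)=v\}.$$
Membership forces $m\in I(1,\bar y)$, so this is a system. The sets with $m=1$ partition $\mathbf W$. Hence $\mathcal S\preceq\mathcal S\wedge\mathcal S(f,C)$ for every system $\mathcal S$.

Call $\mathcal T$ **tame** if $\mathcal T\preceq\mathcal S$ for a finite meet $\mathcal S$ of systems $\mathcal S(f,C)$.

**Lemma 12.** *The system of singletons is tame. If $\mathcal T$ is tame, so is $\operatorname{par}^{-1}\mathcal T$. Moreover, there is one tame $\mathcal S$ with $g^{-1}\mathcal T\preceq\mathcal S$ for all $g$, with a bound on $B_r$ that is uniform for $|g|\le r$.*

*Proof.* Let $f$ be the identity on the finite set $\{\bar y^{-1}y\}$, and take one further value elsewhere. If a reduced product $ay$ lies in this set, then $y$ lies in a fixed finite set. So $f$ is regular, and $\{y\}=Z_{\bar y,\bar y^{-1}y}$.

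For the other assertions it suffices to take $\mathcal T=\mathcal S(f,C)$. Put $F=(\tau_C,f)$.

If $\operatorname{par}y\in Z_{m,v}$, then (H1) gives $m\in D^s_{C_1}(m^{-1}y)$ for a uniform $C_1$. Under this condition, $F^\sharp(m^{-1}y)$ determines $F(m^{-1}\operatorname{par}y)$, where $\sharp$ is taken for $C_1$. Thus $\operatorname{par}^{-1}\mathcal T\preceq\mathcal S(F^\sharp,C_1)$.

A member of $g^{-1}\mathcal T$ meeting $B_r$ is given by a condition on $F(m^{-1}y)$, for some $m$ with $|m|=O(r)$. Call $u\in\Gamma$ *admissible* for $y$ if
$$u\in I(1,m),\qquad u\in D^s_{C_1}(u^{-1}y),\qquad m^{-1}u\in D_{C_1}(u^{-1}y).$$
For suitable fixed constants, the median of $1,m,\bar y$ is admissible. Every admissible $u$ has all its projections near those of this median. So admissible elements lie within a uniform distance $D$ of one another.

Enumerate $\Gamma$, and partition the given member according to the first admissible $u$. For fixed $m$ and $u$, membership in the corresponding part is determined by $F'(u^{-1}y)$, where
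$$F'(y)=\big(F^\sharp(y),(\tau_{C_1}(sy))_{|s|\le D}\big).$$
This function is regular by Lemmas 7 and 11. So each part is a disjoint union of members of $\mathcal S(F',C_1)$. Only polynomially many $u$ and values of $F'$ occur on $B_r$. ∎

Call a sequence indexed by $R\in\mathbb N$ **moderate** if its norm is at most $e^{o(R)}$.

**Lemma 13.** *There are Hilbert norms $\|\cdot\|_R$ on $\mathbb C[\mathbf W]$, dominating the $\ell^2$-norm, with these properties.*

(a) *For large $R$, the set $\mathbf W$ is partitioned into mutually orthogonal "blocks" of $t$-diameter at most $\sqrt R$.*

(b) *For each $C$, the vectors $\delta_y$ with $y\in B_{CR}$ are uniformly moderate. So are the restrictions to $\mathbb C[B_{CR}]$ of the push-forwards by $\operatorname{par}$ and by all $g$ with $|g|\le CR$.*

*Proof.* The partition into fibres of $\operatorname{par}^c$ is tame. Start with the singletons $\mathcal T_0$. Suppose that $\mathcal T_j$ is tame and that each of its members lies in a fibre of $\operatorname{par}^{c_j}$.

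Lemma 12 gives a tame system dominating $\operatorname{par}^{-1}\mathcal T_j$ and all $g^{-1}\mathcal T_j$. The members of these systems have uniformly bounded $t$-diameter. So they meet boundedly many fibres of $\operatorname{par}^{c_{j+1}}$, for some $c_{j+1}>c_j$. Let $\mathcal T_{j+1}$ be the meet of the dominating system with these fibres.

Write $N_j=N_{\mathcal T_j}$. There are polynomials $p_m$ such that, for $j\le m$, $|g|\le r$ and $\phi\in\mathbb C[B_r]$,
$$N_j(g\phi),\ N_j(\operatorname{par}_*\phi)\le p_m(r)N_{j+1}(\phi),\qquad N_{j+1}(\phi)\le p_m(r)\|\phi\|_1.$$
Let $m=m(R)\to\infty$ so slowly that eventually $m\,p_m(R^2)\le e^{\sqrt R}$ and $2c_m+6\le\sqrt R$. Put $L=e^{R/\sqrt m}$, which is moderate, and define
$$\|\phi\|_R^2=\sum_{j=0}^mL^{-2j}N_j(\phi)^2.$$
The blocks are the fibres of $\operatorname{par}^{c_m}$. For either operator $T$ in (b), and $p=p_m(R^2)$, we have for large $R$
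$$\|T\phi\|_R^2\le p^2L^2\|\phi\|_R^2+p^4e^{-2R\sqrt m}\,|B_{CR}|\,N_0(\phi)^2.$$
Since $|B_{CR}|=e^{O(R)}$, this proves (b). ∎

Let $\varepsilon$ be the coordinate projection onto $\delta_o$, and put $Q=\operatorname{par}_*-\varepsilon$. The operator $Q$ is locally nilpotent. Define
$$\rho_q(g)=(1-qQ)^{-1}g(1-qQ)\quad(0\le q\le1),\qquad \rho_*(g)=\rho_1(g)(1-\varepsilon).$$
The representation $\rho_1$ preserves $\ker\varepsilon$ and is trivial on the quotient. So $\rho_*$ is also multiplicative. The difference $\rho_1(g)-\rho_*(g)$ has range supported on $[o,go]$.

**Lemma 14.** (a) *The vector $\rho_q(g)\delta_y$ is supported in $B_{O(|g|+|y|+1)}$. It is also supported in the union of $[o,go]$ and a $t$-ball of fixed radius about $gy$. For $q\in\{0,*\}$, that ball suffices.*

(b) *For $|g|\le CR$, the operators $\rho_q(g)$ and their $q$-derivatives are uniformly moderate on $\mathbb C[B_{CR}]$.*

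*Proof.* The first assertion follows from (H1). Next,
$$\rho_q(g)=g+\sum_{j<8}q^{j+1}Q^j(Qg-gQ)+q^9(1-qQ)^{-1}Q^8(Qg-gQ).\tag{1}$$
We claim that $Q^8(Qg-gQ)\delta_y$ is supported on $[o,go]$. This is clear for $y=o$.

Otherwise put $y_1=gy$ and $y_2=\operatorname{par}_{go}y_1$, so that $(Qg-gQ)\delta_y=Q\delta_{y_1}-\delta_{y_2}$. If this is nonzero, $\mathbf K(o,y_1)$ and $\mathbf K(go,y_1)$ share no final segment. Lemma 9 then gives $\operatorname{par}^4y_1\in[o,go]$. Since $\mathbf K(y_1,y_2)=\emptyset$, it also gives $\operatorname{par}^4y_2\in[o,y_1]$. This proves the claim, and (1) gives the second assertion.

We have $\rho_0(g)=g$. For $y\ne o$, the vector $\rho_1(g)\delta_y$ is supported on the symmetric difference of $[o,y_1]$ and $[o,y_2]$. By Lemma 9, this set is uniformly close to $y_1$. This proves (a).

The path $[o,go]$ has $O(R)$ elements. On its span, $\|\cdot\|_R$ and the $\ell^2$-norm agree up to a moderate factor. So (b) follows from (1) and Lemma 13. ∎

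## 8. Proof of Proposition 1

Apply §§4–7 to each orbit $\mathbf W_i$, obtaining base walls $o_i$, metrics $t_i$ and norms.

### Returning to the group

Add to a finite generating set of $M$ the powers $T^j$, $|j|\le R$, of finitely many Dehn twists representing all curve types. Let $d_R$ be the resulting word metric. Its balls of radius $O(\sqrt R)$ have $e^{o(R)}$ elements.

**Lemma 15.** *There are maps $r_R:\prod_i\mathbf W_i\to\Gamma$ and a constant $C$, independent of $R$, such that*
$$d_R\big(r_R(z'),g\,r_R(z)\big)\le C\Big(1+|g|/R+\sum_it_i(z_i',gz_i)\Big).$$

*Proof.* Join vertices at distance at most $R$ in each annular curve graph. With these graphs, $(M,d_R)$ is hierarchically hyperbolic, with constants independent of $R$.

The projections are uniformly coarsely Lipschitz, since a twist about a short curve changes all other projections boundedly. The other axioms are inherited from $M$, except uniqueness. For uniqueness, suppose that all rescaled projection distances are bounded. By the large links axiom, only boundedly many annuli have large projection. A first one in Behrstock's order has bounded length in the current marking, and its twisting can be removed at bounded $d_R$-cost. Repeating this bounds the distance.

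The distance formula for this structure, together with Lemma 3(b), gives
$$d_R(g,h)\le C\Big(1+|g^{-1}h|/R+\sum_it_i(go_i,ho_i)\Big).\tag{2}$$
Here we use that only finitely many $W\in\mathbf W_i$ have $d_W(\mu,o_i)>2\theta$, by Lemma 4.

By [HHP, Theorem A], $d_R$ is quasi-isometric to an invariant metric $\sigma_R$ for which $\Gamma$ is coarsely dense in its injective hull. The constants in that construction depend only on the hierarchy constants.

There is an equivariant map, $1$-Lipschitz for the supremum distance, from
$$\{f:\Gamma\to\mathbb R: f(h)+f(h')\ge\sigma_R(h,h')\}$$
onto the injective hull [Lg, §3]. By (2), for large $C'$ this set contains
$$f_z(h)=C'\Big(1+|h|/R+\sum_it_i(ho_i,z_i)\Big).$$
Let $r_R(z)$ be a point of $\Gamma$ near the image of $f_z$. The lemma follows from
$$\|f_{z'}-gf_z\|_\infty\le C'\Big(|g|/R+\sum_i t_i(z_i',gz_i)\Big).\qquad∎$$

### Rings of sequences

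Put $\Lambda=\Gamma^n$, $\Sigma=S_n$ and $\mathbb I=\{1,\dots,n\}\times\{1,\dots,k\}$. Each $i\in\mathbb I$ specifies an orbit of walls, on which $\Lambda$ acts through one coordinate. Let $\mathcal H_R$ be the tensor product of the corresponding Hilbert completions. The group $\Sigma$ permutes its factors unitarily.

Consider moderate sequences
$$x_R=\sum_{|g|\le O(R)}x_{R,g}\,g\ \in\ \mathbb K(\mathcal H_R)\otimes(A\rtimes_r\Lambda).$$
Call such a sequence *negligible* if its norm is $O(e^{-cR})$ for some $c>0$. Call it *$i$-local* if, for some $C$, the entry of $x_{R,g}$ from a product of blocks $\beta$ to a product of blocks $\beta'$ vanishes whenever $t_i(\beta_i',g\beta_i)>C\sqrt R$. Locality is preserved by sums and products.

Let $\mathcal R$ be the ring of these sequences modulo negligible ones. Let $\mathcal A$ be the same ring without the factor $\mathbb K(\mathcal H_R)$.

Put $\Omega=[0,1]\sqcup\{*\}$. Consider matrices $(x_{uv})$ indexed by $\mathbb N^{\mathbb I}$, whose entries are such sequences depending on $\omega\in\Omega^{\mathbb I}$. For each entry, bounds must be uniform in $\omega$, and Lipschitz constants in $\omega$ must be moderate. Require, for some $c$ and all $i$:

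- **(P1)** $x_{uv}=0$ if $u_i>v_i+c$.
- **(P2)** $x_{uv}(\omega)$ is $i$-local if $u_i\ge c$ or $\omega_i\in\{0,*\}$.
- **(P3)** If $u_i\ge c$, changing $\omega_i$ from $1$ to $*$ does not change $x_{uv}(\omega)$.

By (P1), matrix products are finite sums and again satisfy these conditions. Dividing by the matrices with negligible entries gives a ring $\mathcal P$. Define $\mathcal D$ in the same way using $\{1,*\}^{\mathbb I}$, so that there is a restriction map $\mathcal P\to\mathcal D$.

A superscript $\mathrm{loc}$ means that all entries are $i$-local for all $i$. The group $\Sigma$ acts on all these rings.

Put $E_*(\mathcal B)=KH_*(\mathcal B\rtimes\Sigma)$, where $KH$ is homotopy algebraic K-theory. It satisfies excision, nil-invariance, polynomial homotopy invariance and matrix stability, and it commutes with filtered colimits. It is additive on orthogonal homomorphisms and invariant under conjugation by isometric multipliers. For $K_0$-regular rings, $KH_0=K_0$. See [We, Co].

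When $\Sigma$ permutes the summands of a direct sum, matrix stability reduces $E_*$ to one summand in each orbit, with its stabilizer in place of $\Sigma$.

**Homotopy principle.** Let $\phi_s$, $s\in[0,1]$, be equivariant endomorphisms obtained by rescaling variables in which elements have moderate Lipschitz constants. Then $\phi_0$ and $\phi_1$ agree on $K_0$ and $KH_*$ of the crossed product. Indeed, at index $R$ put
$$\beta=\bigoplus_{0<l<2^R}\phi_{l/2^R}.$$
Then $\phi_0\oplus\beta$ and $\beta\oplus\phi_1$ differ negligibly.

Applied to polynomial variables, this shows that $\mathcal R\rtimes\Sigma$ and $\mathcal R^{\rm loc}\rtimes\Sigma$ are $K_0$-regular.

### Step 1: a homomorphism $\Pi:\mathcal A\to\mathcal P$

In each factor, let $e_j$ be the orthogonal projection onto $\mathbb C[B_{2^jR}]\ominus\mathbb C[B_{2^{j-1}R}]$, with $e_0$ projecting onto $\mathbb C[B_R]$. These projections preserve blocks. Using tensor products, set
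$$\Pi(x)_{uv}(\omega)=\sum_g e_u\rho_\omega(g)e_v\otimes x_g\,g.$$
Lemma 14(a) gives (P1). For $j$ above a constant, $e_j$ kills everything supported on the paths $[o,go]$ that occur. This gives (P2) and (P3).

For the norm bound we use Higson's localization argument (see [La2]). The group $\Lambda$ has finite Assouad–Nagata dimension [Hu]. Suppose that $x$ is supported in the ball of radius $CR$. In the right-invariant metric, partition $\Lambda$ into boundedly many families of sets of diameter $O(R)$, with the sets in each family more than $2CR$ apart.

In the regular representation, restrict the operator to one such set, containing $h_0$. The factorization
$$\rho_\omega(hh'^{-1})=\rho_\omega(hh_0^{-1})\,\rho_\omega(h_0h'^{-1})$$
writes the restriction as that of $1\otimes x$, multiplied on both sides by diagonal operators. These are moderate by Lemma 14(b). Within one family, the restrictions have orthogonal domains and orthogonal ranges.

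Thus $\|\Pi(x)_{uv}\|\le e^{o(R)}\|x\|$. The product rule gives the same bound for derivatives. So $\Pi$ is a well-defined equivariant homomorphism.

### Step 2: $E_*(\mathcal P^{\rm loc})\cong E_*(\mathcal P)$

For $I\subset\mathbb I$, let $\mathcal P_I$ consist of the matrices whose nonzero rows have bounded $I$-coordinates. It is an ideal by (P1). Filter $\mathcal P$ by the ideals $\sum_{|I|=m}\mathcal P_I$, and filter $\mathcal P^{\rm loc}$ likewise.

Deleting rows preserves (P1)–(P3). Hence the successive quotients are direct sums of rings $\mathcal Q_I$, where $\mathcal Q_I$ consists of the germs of elements of $\mathcal P_I$ as $\min_{i\notin I}u_i\to\infty$. Such germs are $i$-local for $i\notin I$. For $i\in I$, condition (P3) is vacuous.

Replace $\omega_i$ by $s\omega_i$ for all $i\in I$, keeping $*$ fixed. This gives endomorphisms of $\mathcal Q_I$ and $\mathcal Q_I^{\rm loc}$, equivariant for the stabilizer of $I$. At $s=1$ we get the identity. At $s=0$ we get a map into $\mathcal Q_I^{\rm loc}$, by (P2). The homotopy principle and excision prove the claim.

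### Step 3: $E_*(\mathcal R)\cong E_*(\mathcal D)$, and likewise for the local rings

The map places an element at $u=v=0$ and $\omega=(1,\dots,1)$. Let $\mathcal D_m$ be the ideal of elements vanishing whenever $\omega$ has more than $m$ stars.

By (P3), $\mathcal D_0$ is the ring of matrices over $\mathcal R$ with finitely many nonzero rows. It is a union of square-zero extensions of matrix rings, so $E_*(\mathcal R)\cong E_*(\mathcal D_0)$.

For $J\subset\mathbb I$, let $\mathcal D^J$ be the ring of matrices without parameters that satisfy (P1), are $i$-local for $i\in J$, and have nonzero rows bounded in the coordinates outside $J$. It embeds in $\mathcal D$: use the given value when the set of stars is contained in $J$, and zero otherwise. Evaluation gives
$$\mathcal D_m/\mathcal D_{m-1}\cong\bigoplus_{|J|=m}\mathcal D^J.$$

For $J\ne\emptyset$, let $T$ shift every $J$-coordinate by one. The formula $x\mapsto\bigoplus_{l\ge0}T^lxT^{*l}$ has finitely many terms in each entry. It is an Eilenberg swindle on $\mathcal D^J$, equivariant for the stabilizer of $J$. So these quotients have zero $E_*$. The same proof applies to the local rings.

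### Step 4: the class of $\Pi$

Restrict $\Pi$ to $\mathcal D$. At $\omega_i=1$, replace $\rho_1(g)$ by
$$\rho_*(g)+\varepsilon+s(1-\varepsilon)\rho_1(g)\varepsilon.$$
This gives a polynomial homotopy of equivariant homomorphisms. At $s=0$, we obtain the orthogonal sum over $J\subset\mathbb I$ of the homomorphisms using $\rho_*$ in the factors $J$ and $\varepsilon$ in the others.

The term for $J$ factors through $\mathcal D^J$. By the swindle, each $\Sigma$-orbit of nonempty $J$ contributes zero. Under Step 3, the remaining term corresponds to
$$j:\mathcal A\to\mathcal R,\qquad j(x)=(\varepsilon e_0)^{\otimes\mathbb I}\otimes x.$$
By Step 2, every class in the image of $\Pi$ comes from $\mathcal P^{\rm loc}$. Restricting to $\mathcal D^{\rm loc}$ and using Step 3 gives
$$j_*K_0(\mathcal A\rtimes\Sigma)\ \subset\ \operatorname{im}\big(K_0(\mathcal R^{\rm loc}\rtimes\Sigma)\to K_0(\mathcal R\rtimes\Sigma)\big).\tag{3}$$

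### Step 5: conclusion

Idempotents over the unitization of $\mathcal R\rtimes\Sigma$ lift to moderate sequences that are idempotent up to negligible error. Similarities lift in the same way. Holomorphic functional calculus therefore defines a homomorphism
$$\Phi:K_0(\mathcal R\rtimes\Sigma)\to\prod_RK_0(A\rtimes_rG)\Big/\bigoplus_RK_0(A\rtimes_rG).$$
Here we untwist the inner action of $\Sigma$ on $\mathbb K(\mathcal H_R)$.

Represent $\xi\in K_0(A\rtimes_rG)$, up to a scalar idempotent, by the spectral idempotent of a finitely supported almost idempotent. Its power series converges geometrically. The truncations thus define a class $\tilde\xi\in K_0(\mathcal A\rtimes\Sigma)$. Since $j$ tensors with an invariant rank-one idempotent whose range is fixed by $\Sigma$, the class $\Phi(j_*\tilde\xi)$ is the constant sequence $\xi$.

By (3), this sequence is represented by local almost idempotents. Choose a point in each block, and apply Lemma 15 in each coordinate. This assigns to each product of blocks $\beta$ an element $r_R(\beta)\in\Lambda$, equivariantly for $\Sigma$. Conjugate by the invariant unitary multiplier
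$$\sum_\beta 1_\beta\otimes r_R(\beta)^{-1}.$$
This preserves K-theory classes. It moves the $(\beta',\beta)$ entry at $g$ to $r_R(\beta')^{-1}g\,r_R(\beta)$. By locality and Lemma 15, every coordinate of this element has $d_R$-length $O(\sqrt R)$.

The conjugated sequences, and their errors, are therefore supported on $e^{o(R)}$ group elements. Fourier coefficients are contractive, so their $\ell^1$-norms exceed their reduced norms by at most a moderate factor. The errors thus remain negligible in the $\ell^1$-norm.

For large $R$, functional calculus in the $\ell^1$-algebra now produces a class mapping to $\xi$. This proves Proposition 1, and with it Theorem A. ∎
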